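\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Vanishing viscosity limit of Kolmogorov flows]
{Singular Prandtl--Batchelor limits of steady Kolmogorov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady Navier--Stokes flows driven by the Kolmogorov force
$\nu(\sin y,0)$ on the torus with periods $2\pi/\alpha$ and $2\pi$. In 1996
Okamoto reported numerical evidence that some of these smooth flows converge, as
$\nu\to0$, to a nonsmooth Euler flow and develop internal layers. We prove that
this happens for every $\alpha<1$ sufficiently close to $1$. The branch that
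bifurcates from the laminar flow reaches $\nu=0$, and each of its limit points is
an Euler flow with cat's eyes of amplitude asymptotic to an explicit multiple of
$(1-\alpha)^{2/3}$. The limiting vorticity is $C^{1,\gamma}$ for all $\gamma<1$,
but its Laplacian blows up logarithmically along the separatrices.

No approximate solution is used. A compactness--rigidity argument, with test
functions constant along streamlines, shows that the laminar flow is isolated
uniformly in the viscosity. A streamline circulation law then identifies the
limit, its amplitude and its singularity.
\end{abstract}
\maketitle

\section{Introduction}

A steady planar Euler flow can distribute its vorticity over closed streamlines
in infinitely many ways, and few of them arise from steady viscous flows. The
selection rule goes back to Prandtl and Batchelor \cite{P,B}: the viscous and
external forces must together have zero circulation around every closed
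streamline. Flows obeying this rule have been constructed on a disk and on an
annulus \cite{FGLT1,FGLT2}, and by Jia and Tao \cite{JT} in a channel with
counter-moving walls. See \cite{DIN} for the boundary layer in general domains
and \cite{GXX} for restrictions on the possible limits. In these constructions
the limit is a smooth parallel or circular flow, and the layers lie on the walls.

The simplest problem without walls is the one proposed by Kolmogorov \cite{AM}:
a fluid on a flat torus of aspect ratio $\alpha$, driven by a sinusoidal force.
For $\alpha\ge1$ the laminar flow attracts every solution \cite{M}. For
$\alpha<1$ it becomes unstable at small viscosity \cite{MS}, and Yudovich
\cite{Y} showed that secondary steady flows bifurcate from it; see also
\cite{MM}.

What is known about these secondary flows at vanishing viscosity comes from
computation and formal asymptotics \cite{OS,OK,OK1,OK2}; related problems are
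treated in the same way in \cite{KO,GY}. In particular, Okamoto \cite{OK1}
observed that some of them appear to converge to a \emph{nonsmooth} Euler flow,
forming internal layers although the force is analytic and there is no boundary.
We know of no proof of this, nor even of a proof that the secondary flows have a
non-parallel inviscid limit. The Euler equations alone do not decide the matter.
Whether non-parallel steady states exist near a given shear depends on the
regularity in which closeness is measured \cite{LZ,CEW}, and the viscous problem
supplies only an $H^1$ bound on the vorticity.

In this paper we prove that Okamoto's phenomenon occurs for all aspect ratios
slightly below one, and we determine the singularity. The main obstacle is that
the laminar velocity vanishes on two lines. Eddies of unknown size open there,
and there is no explicit smooth limit around which to expand. We overcome this
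by adapting the method that Jia and Tao \cite{JT} developed for a shear with an
interior zero.

\subsection{Mathematical formulation and main results}
Let $0<\alpha<1$ and $\T=(\R/\frac{2\pi}{\alpha}\Z)\times(\R/2\pi\Z)$. We study
\begin{equation}\label{NS}
\mathbf u\cdot\nabla\mathbf u+\nabla p-\nu\Delta\mathbf u=\nu(\sin y,0),\qquad
\nabla\cdot\mathbf u=0,\qquad \int_\T\mathbf u=0 .
\end{equation}
The factor $\nu$ in the force is a normalization: the steady problem with a
fixed force reduces to \eqref{NS} by rescaling the velocity. Write
$\mathbf u=(-\psi_y,\psi_x)$ with $\int\psi=0$, and put
\[
\omega=-\Delta\psi,\qquad \{\psi,f\}=\psi_xf_y-\psi_yf_x=\mathbf u\cdot\nabla f .
\]
Then \eqref{NS} is equivalent to
\begin{equation}\label{vort}
\{\psi,\omega\}=\nu(\Delta\omega+\cos y).
\end{equation}
Solutions with $\omega\in H^1$ are smooth. The laminar solution is
$\psi=\omega=\cos y$.

A function $f$ on $\T$ is called \emph{symmetric} if
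\begin{equation}\label{sym}
f(-x,-y)=f(x,y),\qquad f\big(x+\tfrac\pi\alpha,\pi-y\big)=-f(x,y).
\end{equation}
The bracket of two symmetric functions is symmetric. By a \emph{secondary flow}
we mean a symmetric solution of \eqref{vort} such that
\[
0<\|\omega-\cos y\|_{L^2}\le\tfrac12\|\cos y\|_{L^2}.
\]
The amplitude of the limit is expressed through
\begin{equation}\label{Lambda}
I_j(h)=\int_{-\pi}^{\pi}(\cos x)^j(\cos x-h)_+^{1/2}\,dx,\qquad
\Lambda=\int_{-\infty}^1\frac{I_1(h)^2}{I_0(h)}\,dh\in(0,\infty).
\end{equation}

\begin{theorem}\label{main}
There is $\alpha_0\in(\frac12,1)$ such that the following holds for every
$\alpha\in(\alpha_0,1)$.

\smallskip\noindent
\textup{(i) Existence.} A continuum of solutions bifurcates from the laminar flow
at some $\nu_c>0$. Apart from the bifurcation point it consists of secondary
flows, and it contains one for every $\nu\in(0,\nu_c)$.

\smallskip\noindent
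\textup{(ii) Convergence and selection.} Every sequence $\psi_n$ of secondary
flows with viscosities $\nu_n\to0$ has a subsequence that converges strongly in
$H^3(\T)$ to a steady Euler flow $\psi$. Its vorticity is $\omega=F(\psi)$, where
$F$ is an odd $C^1$ function and
\begin{equation}\label{selection}
F'(c)\int_{\{\psi>c\}}\omega=\int_{\{\psi>c\}}\cos y .
\end{equation}

\smallskip\noindent
\textup{(iii) Cat's eyes.} The limit has exactly four stagnation points: two
centers and two saddles. After a translation by $\pi/\alpha$ in $x$ if necessary,
\begin{equation}\label{amplitude}
\psi=\cos y+A(\cos\alpha x+\rho),\qquad
A=(1+o(1))\Big(\frac{\pi^2(1-\alpha)}{\sqrt2\,\Lambda}\Big)^{2/3},
\end{equation}
with $\|\rho\|_{C^2}=o(1)$. The saddles lie on the levels $\pm c_s$, where
$c_s=\psi(\pi/\alpha,0)$.

\smallskip\noindent
\textup{(iv) Internal layers.} We have $\omega\in C^{1,\gamma}(\T)$ for all
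$\gamma<1$, but
\begin{equation}\label{log}
\lim_{c\to c_s}\frac{F''(c)}{\log|c-c_s|}=\kappa>0,\qquad \kappa=\tfrac16+o(1).
\end{equation}
On every open set $O$ that meets the separatrices $\{|\psi|=c_s\}$, the function
$\Delta\omega$ is unbounded, and $\|\Delta\omega_n\|_{L^\infty(O)}\to\infty$
along the subsequence.

\smallskip
Here $o(1)$ denotes quantities that tend to zero as $\alpha\to1$, uniformly over
all limits $\psi$.
\end{theorem}

That the limit differs from the laminar flow follows from the next result. It
requires neither symmetry nor that $\alpha$ be close to $1$.

\begin{theorem}\label{isolated}
Let $\alpha\in(0,1)$ and $1/\alpha\notin\mathbb N$. There are $r,\nu_*>0$ such
that, for all $\nu\in(0,\nu_*)$, the laminar flow is the only solution of
\eqref{vort} with $\|\omega-\cos y\|_{L^2}\le r$.
\end{theorem}

\begin{remark}
The limiting velocity is $C^{2,\gamma}$ for all $\gamma<1$ and is not $C^{2,1}$.
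The same phenomenon occurs on the square torus when the force is a multiple of
$(\sin ky,0)$ with $k$ large: take $\alpha=(k-1)/k$ and use $\psi_n(kx,ky)$.
\end{remark}

\begin{remark}
We do not prove that the limit in (ii) is independent of the subsequence, and
$\alpha_0$ is not explicit. For every $\alpha\in(\frac12,1)$,
Proposition~\ref{branch} and Theorem~\ref{isolated} show that the branch reaches
$\nu=0$ and stays away from the laminar flow there. We do not identify its limit
when $\alpha\le\alpha_0$.
\end{remark}

\subsection{Main difficulties and ideas of the proof}
The argument has three steps.

\textbf{Step 1. Construction of the secondary flows.}
For the perturbation $\zeta=\omega-\cos y$, the balances of energy and enstrophy
give $\|\nabla\zeta\|_2=\|\zeta\|_2$. This is the classical identity behind
uniqueness for $\alpha\ge1$; see \cite{M}. For $\alpha$ near $1$ it forces a
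symmetric solution to be close to a combination of $\cos\alpha x$ and $\cos y$.
Testing with $\psi^3$ then excludes solutions with
$\|\zeta\|_2=\frac12\|\cos y\|_2$, at every viscosity. The global branch is
therefore trapped near the laminar flow.

\textbf{Step 2. Rigidity across the zeros of the shear.}
We must show that the branch does not fall back onto the laminar flow as
$\nu\to0$. Here we follow the scheme of \cite{JT}: normalize a hypothetical
sequence, pass to the limit without dividing by the shear, use test functions
constant along streamlines to show that the limit is affine, and eliminate the
affine mode with one more test. In \cite{JT} the scheme is applied to a linear
problem, and compactness comes from the constant background vorticity. We apply
it to the nonlinear problem, and use instead that $\omega-\psi$ vanishes for the
laminar flow.

\textbf{Step 3. Streamline circulation and the singularity.}
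As in \cite{JT}, the part of the solution that transport does not see is
controlled by circulations along streamlines. The resulting law is Batchelor's
condition with a force, which has been used formally in this setting
\cite{OK,GY}. We establish it before the shape of the streamlines is known. It
gives a Lipschitz bound on the vorticity, and this bound determines the shape.
The eddies have width $\sqrt A$, as in the theory of nonlinear critical layers
\cite{BB,H}. They dissipate an amount of order $A^{7/2}$, which has to balance a
production of order $(1-\alpha)A^2$. This gives \eqref{amplitude}.

Finally, fluid near a separatrix spends a logarithmically long time at the
saddle. Hence $F''$ can stay bounded only if $FF'=1$ there. But
\eqref{selection} forces $FF'<1$, because inside the eddy the vorticity is
larger than at the saddle while the forcing $\cos y$ is smaller.

\subsection{Organization of the paper}
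Section 2 contains the a priori estimates and the global branch.
Theorem~\ref{isolated} is proved in Section 3. Section 4 analyzes the inviscid
limit and proves Theorem~\ref{main}. The Appendix treats the linearized problem.

We write $\|\cdot\|_p$ for the norm of $L^p(\T)$ and $\delta=1-\alpha$. Unless
stated otherwise, constants $C$ are independent of $\nu$ and of
$\alpha\in(\frac12,1)$.

\section{Construction of the secondary flows}

\subsection{Basic identities}
Set
\[
\phi=\psi-\cos y,\qquad \zeta=\omega-\cos y=-\Delta\phi,\qquad
\theta=\omega-\psi=\zeta-\phi .
\]
Since $\{\psi,\psi\}=0$, equation \eqref{vort} becomes
\begin{equation}\label{theta}
\{\psi,\theta\}=\nu\Delta\zeta=\nu(\Delta\theta-\zeta).
\end{equation}
We call $\chi\in C^1(\T)$ a \emph{first integral} of $\psi$ if
$\{\psi,\chi\}=0$.

\begin{lemma}\label{identities}
For every solution and every first integral $\chi$,
\begin{equation}\label{test}
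\int\nabla\zeta\cdot\nabla\chi=\int\nabla\theta\cdot\nabla\chi+\int\zeta\chi=0 .
\end{equation}
Moreover,
\begin{equation}\label{energy}
\|\nabla\theta\|_2^2=-\int\zeta\theta,\qquad
\|\nabla\zeta\|_2=\|\zeta\|_2,\qquad
\|\zeta\|_2^2=-\int\zeta\cos y .
\end{equation}
If the solution is symmetric and $\alpha>\frac12$, then
$\|\theta\|_\infty\le C\|\zeta\|_2$.
\end{lemma}

\begin{proof}
Multiply \eqref{theta} by $\chi$ and use
$\int\{\psi,\theta\}\chi=-\int\theta\{\psi,\chi\}=0$. This proves \eqref{test}.
Multiplying the two forms of \eqref{theta} by $\theta=\zeta-\phi$ gives the first
two identities in \eqref{energy}. The choice $\chi=\psi$ gives
$\int\zeta\omega=0$, which is the third.

The last bound is the usual drift-independent truncation estimate. For $k\ge0$
let $\theta_k=(\theta-k)_+$ and $E_k=\{\theta>k\}$. By \eqref{sym},
$|E_k|\le\frac12|\T|$, so $\|\theta_k\|_8\le C\|\nabla\theta_k\|_2$. Testing
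\eqref{theta} with $\theta_k$ gives
\[
\|\nabla\theta_k\|_2^2=-\int\zeta\theta_k\le\|\zeta\|_2\|\theta_k\|_8|E_k|^{3/8}.
\]
Hence $(l-k)^8|E_l|\le C\|\zeta\|_2^8|E_k|^3$ for $l>k$. Stampacchia's iteration
lemma \cite[Ch.~II, Lemma B.1]{KS} yields $\theta\le C\|\zeta\|_2$. The lower
bound follows from \eqref{sym}.
\end{proof}

\subsection{A priori estimates}
A symmetric function is a sum of the modes $\cos m\alpha x\cos ny$ with $m+n$
odd and $\sin m\alpha x\sin ny$ with $m+n$ even. Let $\alpha>\frac12$. Then,
except for $\cos\alpha x$ and $\cos y$, all these modes have eigenvalue
$|k|^2=m^2\alpha^2+n^2\ge1+\alpha^2$. We mark their total contribution by
$\sharp$ and write
\begin{equation}\label{modes}
\begin{gathered}
\phi=A\cos\alpha x+B\cos y+\phi^\sharp,\qquad
\zeta=\alpha^2A\cos\alpha x+B\cos y+\zeta^\sharp,\\
\theta=-(1-\alpha^2)A\cos\alpha x+\theta^\sharp .
\end{gathered}
\end{equation}
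The function $\zeta^\sharp$ is obtained from $\theta^\sharp$ by the Fourier
multiplier $|k|^2/(|k|^2-1)$, whose values lie in $(1,5]$.

\begin{proposition}\label{apriori}
Let $\delta$ be sufficiently small and $\nu>0$ arbitrary. Every secondary flow
satisfies $\|\zeta\|_2<\frac12\|\cos y\|_2$ and
\begin{equation}\label{bounds}
\begin{gathered}
|A|\le C\delta^{1/4},\qquad |B|\le CA^2,\qquad
\|\zeta^\sharp\|_{H^1}\le C\delta^{1/2}|A|,\\
\|\zeta\|_\infty+\|\phi\|_{C^1}\le C|A| .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Let $\beta=\|\zeta\|_2^2/\|\cos y\|_2^2\le\frac14$. The third identity in
\eqref{energy} says that $B=-\beta$. The second says that
\[
\|\nabla\zeta^\sharp\|_2^2-\|\zeta^\sharp\|_2^2
=\alpha^4(1-\alpha^2)A^2\|\cos y\|_2^2 .
\]
The left side is at least $\frac15\|\nabla\zeta^\sharp\|_2^2$, which proves the
bound on $\zeta^\sharp$. Parseval's identity now gives
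\begin{equation}\label{circle}
\beta(1-\beta)=A^2(1+O(\delta)).
\end{equation}
In particular $|B|\le CA^2$ and $\|\zeta\|_{H^1}\le C|A|\le C$. The second line
of \eqref{bounds} follows from $H^3\subset C^1$ and Lemma~\ref{identities}.

Put $b=1-\beta$ and $\psi_0=A\cos\alpha x+b\cos y$, so that
$\|\psi-\psi_0\|_{H^3}\le C\delta^{1/2}$. Taking $\chi=\psi^3$ in \eqref{test},
we find
\begin{align*}
0&=\int(A\cos\alpha x-\beta\cos y)\,\psi_0^3+O(\delta^{1/2})\\
&=\tfrac38|\T|\,\big[A^2(A^2+2b^2)-\beta b(b^2+2A^2)\big]+O(\delta^{1/2}).
\end{align*}
By \eqref{circle}, $A^2=\beta b+O(\delta)$. Therefore
\[
\beta(1-\beta)^2(1-2\beta)=O(\delta^{1/2}).
\]
As $\beta\le\frac14$, this gives $\beta\le C\delta^{1/2}$, which is less than
$\frac14$ for small $\delta$. Then \eqref{circle} gives $|A|\le C\delta^{1/4}$.
\end{proof}

\subsection{The global branch}
Let $H$ be the space of symmetric functions in $H^1(\T)$, and let $R=1/\nu$.
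For $\zeta\in H$, equation \eqref{theta} reads
\begin{equation}\label{fixed}
\zeta=R\big(K\zeta+Q(\zeta)\big),\qquad
K\zeta=\Delta^{-1}(\sin y\,\theta_x),\qquad
Q(\zeta)=\Delta^{-1}\{\phi,\zeta\}.
\end{equation}
Both $K$ and $Q$ are continuous from $H$ to $H\cap H^2$ and map bounded sets to
bounded sets. They are therefore compact on $H$, and
$\|Q(\zeta)\|_H\le C\|\zeta\|_H^2$. A real number $R$ is a \emph{characteristic
value} if $I-RK$ is not injective.

We use Rabinowitz's theorem \cite[Theorem 1.3]{R} in the following form. Let
$R_c$ be a characteristic value of odd algebraic multiplicity. In the closure of
the set of solutions $(R,\zeta)\in\R\times H$ with $\zeta\ne0$, let $\mathcal C$
be the connected component of $(R_c,0)$. Then either $\mathcal C$ is unbounded,
or it contains $(R',0)$ for a characteristic value $R'\ne R_c$.

\begin{proposition}\label{branch}
Let $\alpha\in(\frac12,1)$. There is a continuum
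$\mathcal C\subset(0,\infty)\times H$ of solutions of \eqref{fixed} that meets
$\{\zeta=0\}$ at exactly one point $(R_c,0)$ and contains a solution for every
$R>R_c$. If $\delta$ is small, all its other points are secondary flows.
\end{proposition}

\begin{proof}
By Lemma~\ref{linear} in the Appendix, $K$ has exactly one positive
characteristic value $R_c$, and its multiplicity is odd. Let $\mathcal C$ be the
corresponding component. At $R=0$ the only solution is $\zeta=0$. A point
$(R,0)$ can belong to $\mathcal C$ only if $R$ is a characteristic value. Hence
$\mathcal C\subset\{R>0\}$, it meets $\{\zeta=0\}$ only at $(R_c,0)$, and it is
unbounded. By \eqref{energy}, $\|\nabla\zeta\|_2=\|\zeta\|_2\le\|\cos y\|_2$, so
$\mathcal C$ is unbounded in $R$. For small $\delta$, Proposition~\ref{apriori}
shows that the connected set $\mathcal C$ cannot reach
$\|\zeta\|_2=\frac12\|\cos y\|_2$.
\end{proof}

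\section{Uniform isolation of the laminar flow}

\begin{proof}[Proof of Theorem~\ref{isolated}]
Suppose the theorem fails. Then there are solutions with $\nu_n\to0$ and
$0<\|\zeta_n\|_2\to0$. By \eqref{energy}, $\zeta_n/\|\zeta_n\|_2$ is bounded in
$H^1$. Along a subsequence it converges weakly in $H^1$ and strongly in $L^2$ to
a function $\zeta_0$ with
\[
\|\zeta_0\|_2=1,\qquad \int\zeta_0=0 .
\]
Let $\phi_0=(-\Delta)^{-1}\zeta_0$ and $\theta_0=\zeta_0-\phi_0$. Note also that
$\psi_n\to\cos y$ in $H^3$, and hence in $C^1$.

\smallskip\noindent
\textbf{The limit depends only on $y$.}
Divide \eqref{theta} by $\|\zeta_n\|_2$ and let $n\to\infty$. We obtain
$\sin y\,\partial_x\theta_0=0$. Since $\partial_x\theta_0\in L^2$ and $\sin y$
vanishes only on a null set, $\partial_x\theta_0=0$. Thus the Fourier
coefficients of $\phi_0$ satisfy
\[
(m^2\alpha^2+l^2-1)\widehat{\phi_0}(m,l)=0\qquad(m\ne0,\ l\in\Z).
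\]
The first factor never vanishes, because $1/\alpha\notin\mathbb N$. Hence
$\zeta_0=\zeta_0(y)$.

\smallskip\noindent
\textbf{The limit is piecewise affine.}
Let $g\in C_c^\infty(-1,1)$. Define $\chi_n=g(\psi_n)$ for $0<y<\pi$ and
$\chi_n=0$ elsewhere. For large $n$, $g(\psi_n)$ vanishes near $y=0$ and $y=\pi$,
so $\chi_n$ is a smooth first integral of $\psi_n$. Dividing \eqref{test} by
$\|\zeta_n\|_2$ and passing to the limit gives
\[
\int_0^\pi\zeta_0'(y)\,\frac{d}{dy}g(\cos y)\,dy=0 .
\]
Every function in $C_c^\infty(0,\pi)$ has the form $g(\cos y)$. So $\zeta_0$ is
affine on $(0,\pi)$, and in the same way on $(\pi,2\pi)$. As $\zeta_0$ is
continuous and periodic, its slopes on the two intervals are $s$ and $-s$ for
some $s$.

\smallskip\noindent
\textbf{The affine mode vanishes.}
Now take $\chi=\psi_n$ in \eqref{test}. In the limit,
\[
0=\int_0^{2\pi}\zeta_0'(y)\sin y\,dy=4s .
\]
Thus $\zeta_0$ is a constant with mean zero. This contradicts $\|\zeta_0\|_2=1$.
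\end{proof}

\section{The inviscid limit}

Let $\delta$ be small, and let $\psi_n$ be secondary flows with $\nu_n\to0$. By
\eqref{energy}, after passing to a subsequence,
\[
\zeta_n\rightharpoonup\zeta\ \text{ in }H^1,\qquad
\zeta_n\to\zeta\ \text{ in }L^2,\qquad \psi_n\to\psi\ \text{ in }C^1 .
\]
We call $\psi$ a \emph{limit flow}. From now on $\phi,\zeta,\theta,\omega,A,B$
refer to $\psi$. The limit is symmetric and satisfies \eqref{bounds}. By
Theorem~\ref{isolated}, $\zeta\ne0$, and so $A\ne0$. Translation by $\pi/\alpha$
preserves \eqref{vort} and \eqref{sym} and changes the sign of $A$. We may
therefore assume that $A>0$. Passing to the limit in \eqref{theta} and
\eqref{test} gives
\begin{equation}\label{limit}
\{\psi,\theta\}=0\ \text{ a.e.},\qquad
\int\nabla\zeta\cdot\nabla g(\psi)=0\quad\text{for all }g\in C^1(\R).
\end{equation}
In particular $\psi$ is a steady Euler flow. We take $y\in[-\pi,\pi]$. By
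\eqref{bounds}, the set $\{\psi\ge0\}$ lies in the cylinder
$Z=\{|y|<2\pi/3\}$.

\subsection{The streamline circulation law}
At this stage $\psi$ need not be $C^2$, and the structure of its critical set is
unknown.

\begin{lemma}\label{circulation}
Let $c\ge0$ be a regular value of $\psi$, and let $\ell$ be a component of
$\{\psi=c\}$. Then there is a domain $D\subset Z$, which is either a disk bounded
by $\ell$ or an annulus bounded by $\ell$ and $-\ell$, such that
\begin{equation}\label{area}
|D|\le C\int_D\omega,\qquad \int_D\omega=\int_{\partial D}|\nabla\psi|\,ds .
\end{equation}
Near $\partial D$ we have $\theta=G(\psi)$ with $G\in C^1$, and
\begin{equation}\label{Gprime}
G'(c)=-\frac{\int_D\zeta}{\int_D\omega},\qquad |G'(c)|\le CA .
\end{equation}
\end{lemma}

\begin{proof}
The set $\ell$ is a closed $C^1$ curve in $Z$. If it is contractible, let $D$ be
the disk it bounds. Otherwise $\ell$ separates the two ends of $Z$. If $-\ell$
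were equal to $\ell$, the reflection $(x,y)\mapsto(-x,-y)$ would exchange the two
sides of $\ell$. This is impossible, since $\psi$ is even and $\psi-c$ changes
sign across $\ell$. So $\ell$ and $-\ell$ are disjoint, and we let $D$ be the
annulus between them.

If $\ell\subset\{|y|\le\pi/3\}$, then $D$ lies in the same strip. There
$\omega\ge\frac12-CA\ge\frac14$, so $|D|\le4\int_D\omega$. If not, then
$c\le\frac12+CA$. In that case $\{\psi=c\}$ lies in $\{\pi/4<|y|<2\pi/3\}$, where
$|\psi_y|\ge\frac12$ and $y\psi_y<0$. The level set then consists of two graphs
over $x$, we have $D=\{\psi>c\}$, and
$\int_D\omega=\int_{\partial D}|\nabla\psi|\,ds\ge2\pi$. This proves the
inequality in \eqref{area}. The outer normal derivative of $\psi$ has one sign on
$\partial D$, by evenness. Since $\int_D\omega>0$, it is negative, and the
identity in \eqref{area} follows.

For small $\epsilon>0$, let $N$ be the union of the components of
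$\{|\psi-c|<\epsilon\}$ that meet $\partial D$. It is foliated by the boundaries
of nested domains $D_t$, $|t-c|<\epsilon$, with $\psi=t$ on $\partial D_t$ and
$D_c=D$. Locally in $N$, the function $\psi$ together with $x$ or $y$ is a $C^1$
coordinate system. So \eqref{limit} gives $\theta=G(\psi)$ on $N$ with
$G\in H^1$. If $N$ has two components, evenness shows that $G$ is the same on
both.

Let $g$ be smooth, with $g=0$ on $(-\infty,c-\frac\epsilon2]$ and $g=1$ on
$[c+\frac\epsilon2,\infty)$. Define
\[
\chi_n=g(\psi_n)\ \text{ on }N,\qquad \chi_n=1\ \text{ on }D\setminus N,\qquad
\chi_n=0\ \text{ elsewhere}.
\]
For large $n$ this is a smooth first integral of $\psi_n$. It converges in $C^1$
to $\chi=\int g'(t)\mathbf 1_{D_t}\,dt$. Passing to the limit in \eqref{test} and
using the coarea formula, we obtain
\[
\int g'(t)\Big[G'(t)\int_{D_t}\omega+\int_{D_t}\zeta\Big]dt=0 .
\]
The admissible functions $g'$ span
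$C_c^\infty(c-\frac\epsilon2,c+\frac\epsilon2)$, so the bracket vanishes. The
two integrals in it are continuous in $t$. Hence $G$ is $C^1$ near $c$ and the
formula in \eqref{Gprime} holds. The bound follows from \eqref{area} and
$\|\zeta\|_\infty\le CA$.
\end{proof}

\begin{lemma}\label{C2}
We have $\|\nabla\theta\|_\infty\le CA$, and $\psi=\cos y+A(\cos\alpha x+\rho)$
with $\|\rho\|_{C^2}\le C\delta^{1/8}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{circulation} and \eqref{sym}, $|\nabla\theta|\le CA$ almost
everywhere on the union of the regular level sets. We claim that the critical
levels fill a null set. Since $\psi\in H^3\subset W^{2,p}$ with $p>2$, its
critical values have measure zero; this is the Morse--Sard theorem for planar
$W^{2,p}$ functions \cite{dP}. By the coarea formula, $\nabla\psi=0$ almost
everywhere on the union of the critical levels. On $\{\nabla\psi=0\}$ we have
$\Delta\psi=0$ almost everywhere. But on this set $|\sin y|\le CA$, and so
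$|\Delta\psi|\ge\frac12$. This proves the claim and the first assertion.

Consequently $\|\nabla\theta^\sharp\|_\infty\le CA$, while
$\|\theta^\sharp\|_2\le C\delta^{1/2}A$ by \eqref{bounds}. Interpolation gives
\[
\|\theta^\sharp\|_{C^{0,1/2}}
\le C\|\theta^\sharp\|_2^{1/4}\|\nabla\theta^\sharp\|_\infty^{3/4}
\le C\delta^{1/8}A .
\]
Apply Schauder's estimate to $-\Delta\phi^\sharp=\theta^\sharp+\phi^\sharp$,
using $\|\phi^\sharp\|_{C^1}\le C\delta^{1/2}A$. We get
$\|\phi^\sharp\|_{C^2}\le C\delta^{1/8}A$. Finally,
$|B|\le CA^2\le C\delta^{1/4}A$.
\end{proof}

\subsection{Structure of the streamlines}
By Lemma~\ref{C2}, for each $x$ the function $\psi(x,\cdot)$ has exactly one
critical point $Y(x)$ with $|y|\le2\pi/3$. It is a nondegenerate maximum, and
$Y$ is an odd periodic $C^1$ function with $|Y|\le CA$. Let
$m(x)=\psi(x,Y(x))$. Then $m'=\psi_x$ and $m''=\psi_{xx}-\psi_{xy}^2/\psi_{yy}$
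along $y=Y(x)$, so
\[
m=1+A\cos\alpha x+o(A)\quad\text{in }C^2 .
\]
Since $m$ is even and periodic, its only critical points are $0$ and
$\pi/\alpha$, and both are nondegenerate. Thus $\psi$ has exactly two critical
points in $Z$:
\begin{itemize}
\item a nondegenerate maximum at $(0,0)$, with value $c_e=1+A+o(A)$;
\item a nondegenerate saddle $z_s=(\pi/\alpha,0)$, with value $c_s=1-A+o(A)$.
\end{itemize}
By \eqref{sym} there are exactly two more, with values $-c_e$ and $-c_s$. From
now on,
\[
D_c=\{\psi>c\},\qquad \Gamma(c)=\int_{D_c}\omega,\qquad M(c)=\int_{D_c}\cos y .
\]
The set $D_c$ is a disk for $c_s<c<c_e$ and an annulus for $0\le c<c_s$. In both
cases it is the domain $D$ of Lemma~\ref{circulation}.

\begin{proposition}\label{structure}
We have $\omega=F(\psi)$ on $\T$, where $F\in C^1([-c_e,c_e])$ is odd,
$|F'-1|\le CA$, and \eqref{selection} holds. Moreover,
\begin{equation}\label{equality}
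\|\nabla\theta\|_2^2=-\int\zeta\theta,
\end{equation}
and $\psi_n\to\psi$ strongly in $H^3$.
\end{proposition}

\begin{proof}
By Lemma~\ref{circulation}, $\theta$ takes a constant value $G(c)$ on each
regular level $\{\psi=c\}$, $c\ge0$. Since $\theta$ is continuous and symmetric,
$G$ extends to a continuous odd function on $[-c_e,c_e]$ with $\theta=G(\psi)$.
Put $F(c)=c+G(c)$. By \eqref{Gprime}, $F'=M/\Gamma$ for $0\le c<c_e$, $c\ne c_s$.
The level sets are null, so $M/\Gamma$ is continuous across $c_s$. It tends to
$1/\omega(0,0)$ as $c\to c_e$. Hence $F\in C^1$. By \eqref{sym}, $M$ and $\Gamma$
are even in $c$, so \eqref{selection} holds for negative $c$ too.

Extend $G$ to a $C^1$ function on $\R$ and take $g=G$ in \eqref{limit}. This
gives \eqref{equality}. By \eqref{energy},
\[
\|\nabla\theta_n\|_2^2=-\int\zeta_n\theta_n\longrightarrow
-\int\zeta\theta=\|\nabla\theta\|_2^2 .
\]
So $\theta_n\to\theta$ strongly in $H^1$, and the same is true of
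$\zeta_n=\theta_n+\phi_n$.
\end{proof}

\subsection{The amplitude of the eddies}
In this subsection limits are taken as $\alpha\to1$, along arbitrary sequences
of limit flows. Recall that $A\to0$. Introduce the inner variables
\[
x'=\alpha x,\qquad y=\sqrt A\,\eta,\qquad c=1+Ah .
\]
By Lemma~\ref{C2},
\begin{equation}\label{inner}
\frac{\psi-1}{A}\longrightarrow\cos x'-\frac{\eta^2}{2}
\quad\text{locally uniformly},
\end{equation}
and $D_c\subset\{\eta^2\le C(1+|h|)\}$ for $c\ge0$. Let
$P(c)=\int_{D_c}\cos\alpha x$. Since $\omega\to1$ uniformly for bounded $\eta$,
it follows that
\begin{equation}\label{innerint}
\frac{\Gamma(c)}{\sqrt A}\to2\sqrt2\,I_0(h),\qquad
\frac{P(c)}{\sqrt A}\to2\sqrt2\,I_1(h),
\end{equation}
locally uniformly in $h<1$.

\begin{lemma}\label{Ilemma}
We have
\[
\mathcal I:=2\int_0^{c_e}\frac{P(c)^2}{\Gamma(c)}\,dc
=\big(4\sqrt2\,\Lambda+o(1)\big)A^{3/2}.
\]
\end{lemma}

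\begin{proof}
Write $\mathcal I=2A^{3/2}\int f(h)\,dh$ with $f=A^{-1/2}P^2/\Gamma$. The
integral runs over $-1/A<h<(c_e-1)/A$, and the upper endpoint tends to $1$. By
\eqref{innerint}, $f\to2\sqrt2\,I_1^2/I_0$ pointwise. It remains to dominate $f$.

Fix a large constant $L$. For $h\ge-L$, \eqref{area} gives
$f\le CA^{-1/2}|D_c|\le C_L$. For $h\le-L$, the boundary of $D_c$ consists of two
graphs on which $\cos y=c+O(A)$. In this range $\arccos c$ and $\sqrt{1-c^2}$ are
both comparable to $\sqrt{A|h|}$, so the graphs are
\[
y=\pm\arccos c+O\big(\sqrt{A/|h|}\big).
\]
As $\cos\alpha x$ has mean zero, $|P|\le C\sqrt{A/|h|}$. Also
$\Gamma\ge C^{-1}|D_c|\ge C^{-1}\sqrt{A|h|}$. Hence $f\le C|h|^{-3/2}$, and
dominated convergence applies.
\end{proof}

\begin{proposition}\label{ampprop}
We have $A^{3/2}=(1+o(1))\,\pi^2\delta/(\sqrt2\,\Lambda)$.
\end{proposition}

\begin{proof}
Let $\tilde\zeta=\zeta-\alpha^2A\cos\alpha x=B\cos y+\zeta^\sharp$. By
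\eqref{modes} and \eqref{bounds},
$\|\tilde\zeta\|_2\le C(A^2+\|\theta\|_2)$. The coarea formula, \eqref{area} and
\eqref{Gprime} give
\[
\|\nabla\theta\|_2^2=2\int_0^{c_e}G'(c)^2\,\Gamma(c)\,dc
=2\int_0^{c_e}\Big(\alpha^2AP(c)+\int_{D_c}\tilde\zeta\Big)^2\frac{dc}{\Gamma(c)} .
\]
By \eqref{area},
$\big(\int_{D_c}\tilde\zeta\big)^2\le|D_c|\,\|\tilde\zeta\|_2^2
\le C\Gamma(c)\|\tilde\zeta\|_2^2$. The triangle inequality in $L^2(dc/\Gamma)$
therefore yields
\begin{equation}\label{triangle}
\Big|\,\|\nabla\theta\|_2-\alpha^2A\,\mathcal I^{1/2}\Big|
\le C\big(A^2+\|\theta\|_2\big).
\end{equation}
Together with Lemma~\ref{Ilemma} and Poincar\'e's inequality, this shows that
$A^{7/4}\le C\|\nabla\theta\|_2$. In particular $A^2=o(\|\nabla\theta\|_2)$.

We claim that
\begin{equation}\label{concentration}
\|\theta\|_2=o(\|\nabla\theta\|_2).
\end{equation}
This is a second rigidity argument. Use the variables $(x',y)$, so that the torus
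is fixed. If \eqref{concentration} fails, then along a sequence
$\theta/\|\nabla\theta\|_2$ converges weakly in $H^1$ to some $\theta_0\ne0$.
Since $\{\psi,\theta\}=0$ and $\psi\to\cos y$ in $C^1$, we have
$\theta_0=\theta_0(y)$, as in Section 3. Hence
$\theta^\sharp/\|\nabla\theta\|_2$ has the same limit. Because
$B=o(\|\nabla\theta\|_2)$, it follows that $\tilde\zeta/\|\nabla\theta\|_2$
converges weakly in $H^1$ to a function $\zeta_0(y)$. This function is obtained
from $\theta_0$ by the multiplier $|k|^2/(|k|^2-1)$. So it is even, has mean
zero, and is not identically zero.

For smooth $g$, \eqref{limit} gives
\[
\int\nabla\tilde\zeta\cdot\nabla g(\psi)
=-\alpha^4A\int\cos\alpha x\,\big(g(\psi)-g(\cos y)\big)=O(A^2).
\]
Divide by $\|\nabla\theta\|_2$, pass to the limit and use evenness. We obtain
\[
\int_0^\pi\zeta_0'(y)\,g'(\cos y)\sin y\,dy=0\quad\text{for all smooth }g .
\]
Thus $\zeta_0'=0$, and so $\zeta_0=0$. This contradiction proves
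\eqref{concentration}.

Now \eqref{triangle} and Lemma~\ref{Ilemma} give
$\|\nabla\theta\|_2^2=(4\sqrt2\,\Lambda+o(1))A^{7/2}$. On the other hand, by
\eqref{equality} and \eqref{modes},
\[
\|\nabla\theta\|_2^2=2\pi^2\alpha(1-\alpha^2)A^2-\int\zeta^\sharp\theta^\sharp .
\]
The last integral is $O(\|\theta\|_2^2)=o(\|\nabla\theta\|_2^2)$. Hence
$4\sqrt2\,\Lambda A^{7/2}=(4\pi^2+o(1))\,\delta A^2$.
\end{proof}

\subsection{The singularity on the separatrices}

\begin{proposition}\label{singular}
The limit \eqref{log} holds, and $\omega\in C^{1,\gamma}(\T)$ for every
$\gamma<1$.
\end{proposition}

\begin{proof}
We first fix $\alpha$ and the limit flow, and allow constants to depend on them.
For a regular value $c$ let $T(c)=\int_{\{\psi=c\}}|\nabla\psi|^{-1}ds$. Then
\[
\Gamma'(c)=-F(c)T(c),\qquad
M'(c)=-\int_{\{\psi=c\}}\frac{\cos y}{|\nabla\psi|}\,ds .
\]
Differentiating $F'=M/\Gamma$ shows that $F$ is $C^2$ at regular values and
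\begin{equation}\label{F2}
\Gamma(c)F''(c)=-\big(1-F(c)F'(c)\big)T(c)
+\int_{\{\psi=c\}}\frac{1-\cos y}{|\nabla\psi|}\,ds .
\end{equation}

Near a critical point $(x_0,0)$ we use the Morse coordinates
\[
\xi_1=\operatorname{sgn}(x-x_0)\,|m(x)-m(x_0)|^{1/2},\qquad
\xi_2=\operatorname{sgn}(y-Y(x))\,(m(x)-\psi)^{1/2}.
\]
Since $\psi$ and $m$ are $C^2$, with $\psi_{yy}\ne0$ and $m''\ne0$, Taylor's
formula shows that these form a $C^1$ chart.

At the saddle, $\psi=c_s+\xi_1^2-\xi_2^2$ and $dx\,dy=j\,d\xi_1d\xi_2$. Here $j$
is continuous, and $j(0)=2/\lambda$ with
$\lambda=|\det\nabla^2\psi(z_s)|^{1/2}$. For $t=c-c_s>0$, each of the two
branches $\xi_1=\pm(\xi_2^2+t)^{1/2}$ contributes
$\frac12\int j\,(\xi_2^2+t)^{-1/2}d\xi_2$ to $T(c)$. For $t<0$ the roles of
$\xi_1$ and $\xi_2$ are exchanged. The part of the level set outside the chart
contributes $O(1)$. Hence
\[
\lim_{c\to c_s}\frac{T(c)}{-\log|c-c_s|}=\frac2\lambda .
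\]
The last integral in \eqref{F2} stays bounded as $c\to c_s$, because
$1-\cos y\le C|\nabla\psi|$ near $z_s$. So the limit in \eqref{log} exists and
equals
\[
\kappa=\frac{2\big(1-F(c_s)F'(c_s)\big)}{\lambda\,\Gamma(c_s)}
=\frac{2W}{\lambda\,\Gamma(c_s)^2},\qquad W=\Gamma(c_s)-F(c_s)M(c_s).
\]
We write
\begin{equation}\label{W}
W=\int_{D_{c_s}}\Big[\big(F(\psi)-F(c_s)\big)+F(c_s)(1-\cos y)\Big].
\end{equation}
Since $F'>0$ and $F(c_s)=1+O(A)>0$, both terms in the bracket are positive almost
everywhere. Therefore $\kappa>0$.

We turn to the regularity of $\nabla\omega=F'(\psi)\nabla\psi$. The function
$F''$ has only logarithmic singularities at $\pm c_s$. So $F'$ is H\"older
continuous of every order $\gamma<1$ on compact subsets of $(-c_e,c_e)$. Near the
maximum, $\psi=c_e-\xi_1^2-\xi_2^2$. There $T$ is bounded, and $\Gamma(\psi)$ is
comparable to $c_e-\psi$ and hence to $|\nabla\psi|^2$. By \eqref{F2},
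\[
\nabla^2\omega=F''(\psi)\nabla\psi\otimes\nabla\psi+F'(\psi)\nabla^2\psi
\]
is bounded near the maximum, and by symmetry near the minimum. Thus
$\omega\in C^{1,\gamma}(\T)$.

Finally let $\alpha\to1$. Lemma~\ref{C2} gives $\lambda=(1+o(1))\sqrt A$. As
$I_0(-1)=4\sqrt2$, \eqref{innerint} gives $\Gamma(c_s)=(16+o(1))\sqrt A$. By
\eqref{inner} and $F'=1+O(A)$, the bracket in \eqref{W}, divided by $A$,
converges uniformly to
\[
\big(1+\cos x'-\tfrac12\eta^2\big)+\tfrac12\eta^2=1+\cos x' .
\]
Hence
\[
A^{-3/2}W\longrightarrow2\sqrt2\int_{-\pi}^\pi(1+\cos x')^{3/2}\,dx'=\frac{64}{3},
\qquad\kappa\longrightarrow\frac{2\cdot64}{3\cdot16^2}=\frac16 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\alpha_0$ so close to $1$ that the finitely many smallness conditions on
$\delta$ used above hold. Part (i) is Proposition~\ref{branch}, with
$\nu_c=1/R_c$. Part (ii) is Proposition~\ref{structure}. Part (iii) follows from
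Lemma~\ref{C2}, the description of the critical points in Section 4.2, and
Proposition~\ref{ampprop}.

The first sentence of (iv) is Proposition~\ref{singular}. Away from the critical
levels,
\[
\Delta\omega=F''(\psi)|\nabla\psi|^2-F(\psi)F'(\psi).
\]
An open set $O$ that meets $\{|\psi|=c_s\}$ contains a point of this set at which
$\nabla\psi\ne0$. By \eqref{log} and the oddness of $F$, the function
$\Delta\omega$ is unbounded near that point. If $\Delta\omega_n$ were bounded in
$L^\infty(O)$ along a further subsequence, its distributional limit
$\Delta\omega$ would be bounded on $O$. Hence
$\|\Delta\omega_n\|_{L^\infty(O)}\to\infty$.
\end{proof}

\section{Appendix}

\textbf{The characteristic value of the linearized problem.}
The following lemma is essentially contained in \cite{MS,Y}, where continued
fractions are used. We give a direct proof in our symmetry class.

\begin{lemma}\label{linear}
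Let $\alpha\in(\frac12,1)$. The operator $K$ in \eqref{fixed} has exactly one
positive characteristic value, and its algebraic multiplicity is odd.
\end{lemma}

\begin{proof}
The operator $K$ preserves each subspace $H_m\subset H$ of functions with
horizontal frequencies $\pm m\alpha$, and it vanishes on $H_0$. If
$\zeta=RK\zeta$, then multiplying $\Delta\zeta=R\sin y\,\theta_x$ by $\theta$
gives $\|\nabla\zeta\|_2=\|\zeta\|_2$. For $0\ne\zeta\in H_m$ with $m\ge2$ this
is impossible, since $2\alpha>1$. It therefore suffices to work in $H_1$.

On $H_1$ the map $\zeta\mapsto\theta$ is an isomorphism. It conjugates $I-RK$ to
$I+RE^{-1}J$, where $J=\sin y\,\partial_x$ and $E$ is the Fourier multiplier
$|k|^4/(|k|^2-1)$. Let $e=\cos\alpha x/\|\cos\alpha x\|_2$. Then $Ee=-de$ with
$d=\alpha^4/(1-\alpha^2)>0$. Let $H_1'$ be the $L^2$-orthogonal complement of $e$
in $H_1$, and let $\Pi$ be the $L^2$-orthogonal projection that removes the
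component along $e$. On $H_1'$ the form $[f,g]=\int(Ef)g$ is an inner product
equivalent to that of $H^1$. With respect to it, $S=E^{-1}\Pi J$ is compact and
skew-adjoint.

Put $v=E^{-1}Je$, a nonzero element of $H_1'$. On $H_1=\R e\oplus H_1'$ the
operator $I+RE^{-1}J$ acts by
\[
(t,f)\longmapsto\Big(t+\frac Rd[f,v],\ (I+RS)f+Rtv\Big).
\]
The operator $I+RS$ is invertible for all real $R$, so its Leray--Schauder index
is $1$. Let $w_R=R(I+RS)^{-1}v$. The Schur complement of $I+RS$ is
\[
\sigma(R)=1-\frac Rd[w_R,v]=1-\frac{[w_R,w_R]}{d}.
\]
By block triangular factorization, $I-RK$ is invertible exactly when
$\sigma(R)\ne0$, and its index is then the sign of $\sigma(R)$.

Let $\mu$ be the spectral measure of the nonnegative operator $-S^2$ associated
with $v$. Then
\[
[w_R,w_R]=\int_{[0,\infty)}\frac{R^2}{1+R^2s}\,d\mu(s).
\]
This is continuous and strictly increasing in $R\ge0$, and it vanishes at $R=0$.
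We claim that it is unbounded. Otherwise $w_R$ has a weak limit point $w\in H_1'$
as $R\to\infty$, and $Sw=v$. This means that
$\sin y\,\partial_x(w-e)=c\cos\alpha x$ for some constant $c$. Since
$\partial_x(w-e)\in L^2$ and $1/\sin y\notin L^2$, we must have $c=0$. Then
$w=e$, which contradicts $w\perp e$.

So $\sigma$ has exactly one positive zero $R_c$ and changes sign there. When $R$
crosses a characteristic value, the index is multiplied by $-1$ raised to the
algebraic multiplicity. Hence the multiplicity of $R_c$ is odd.
\end{proof}

\end{document}
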